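\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ThmOne}{Theorem 1}
\newtheorem*{ThmTwo}{Theorem 2}
\newtheorem*{ThmThree}{Theorem 3}
\newtheorem*{QOne}{Question 1}
\newtheorem*{QTwo}{Question 2}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\el}{\mathsf{e}}
\newcommand{\di}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Topological Entropy of Commuting Diffeomorphisms\\ and Friedland's Entropy of $\Z^k$-actions}
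\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{130mm}
{\bf Abstract}: Topological entropy is subadditive on commuting $C^\infty$ diffeomorphisms, by a theorem of Hu. We prove that this fails in every finite class of smoothness. For each $r<\infty$, every closed manifold of dimension at least $9$ carries two commuting $C^r$ diffeomorphisms of zero entropy whose composition has positive entropy. More generally, we determine all the functions $n\mapsto h(\alpha(n))$ given by smooth $\Z^k$-actions $\alpha$. In class $C^\infty$ they are the seminorms, and in class $C^r$ they are all the homogeneous functions of at most linear growth. As an application, we show that the same threshold governs Zhu's question on Friedland's entropy. A formula in terms of Lyapunov exponents and dimensions of the invariant measures holds for all $C^\infty$ actions without coincidence points, and no such formula exists for $C^r$ actions.
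\end{minipage}
\end{center}

\section{Introduction}

The known entropy formulas for random $\Z^k$-actions and for Friedland's entropy rest on one principle: the entropy of a product of commuting diffeomorphisms is controlled by the factors. In this paper we find the exact smoothness needed for this principle to hold for topological entropy.

Throughout, $M$ is a closed $C^\infty$ Riemannian manifold of dimension $d$, and $r$ is a positive integer unless $r=\infty$ is explicitly allowed. For a diffeomorphism $F$ we write $h(F)$ for its topological entropy, $h_\mu(F)$ for its entropy with respect to an invariant probability measure $\mu$, and
$$
R(F)=\lim_{n\to\infty}\frac1n\log\sup_{x\in M}\|DF^n(x)\|.
$$
The generators of a $\Z^k$-action $\alpha$ on $M$ are $f_i=\alpha(e_i)$, $1\le i\le k$. An invariant measure is called \emph{$\alpha$-ergodic} if it is ergodic for the whole group.

Section 2 contains the main construction. Theorems 1 and 2 below are proved in Section 3, and Theorem 3 in Section 4.

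\subsection{Topological entropy of commuting diffeomorphisms}

For commuting maps $f$ and $g$, consider the inequality
\begin{equation}\label{sub}
h(f\circ g)\le h(f)+h(g).
\end{equation}
Goodwyn \cite{Goodwyn} showed in 1972 that it can fail for homeomorphisms of compact spaces. In 1993 Hu \cite{Hu} proved that
\begin{equation}\label{submu}
h_\mu(f\circ g)\le h_\mu(f)+h_\mu(g)
\end{equation}
whenever $f,g$ are commuting $C^2$ diffeomorphisms of $M$ preserving $\mu$, and that (\ref{sub}) holds for commuting $C^\infty$ diffeomorphisms. The measure-theoretic result has since been refined and extended, see \cite{BRW}, \cite{DQ} and \cite{LZ}. As far as we know, the topological problem between these two extremes has remained open.

\begin{QOne}
Does (\ref{sub}) hold for commuting $C^r$ diffeomorphisms, for $r=1$, for $r=2$, or at least for some finite $r$?
\end{QOne}

Our main result is that it does not, even when the right-hand side vanishes.

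\begin{ThmOne}
Let $1\le r<\infty$ and $\dim M\ge 9$. There are a $C^r$ diffeomorphism $f$ and a $C^\infty$ diffeomorphism $g$ of $M$ such that
$$
f\circ g=g\circ f,\qquad h(f)=h(g)=0,\qquad h(f\circ g)=1.
$$
They are the time-one maps of commuting vector fields supported in a ball. Moreover $R(f\circ g)\le Cr$, where $C$ is an absolute constant.
\end{ThmOne}

For $r\ge2$, Hu's argument and Buzzi's bound on tail entropy give (see Lemma \ref{average})
\begin{equation}\label{defect}
h(f\circ g)\le h(f)+h(g)+\frac dr\,R(f\circ g).
\end{equation}
By Theorem 1, the last term is sharp up to a factor independent of $r$.

The strategy is as follows. We construct a flow of positive entropy and a path of its smooth conjugates which ends, in a $C^r$ manner, at a flow of zero entropy. The map $f\circ g$ preserves the parameter of the path and runs these flows. The map $g$ uses the conjugacies to push the parameter very slowly towards the end of the path, where no entropy is left.

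That entropy can be lost in a $C^r$ limit goes back to Misiurewicz \cite{Mis73}. The difficulty here is to lose it inside a single conjugacy class. We do this by writing the time-$T$ map of a chaotic flow \emph{exactly} as a product of boundedly many simple factors, which are then applied in turn along a horocycle flow. Several ingredients come from other contexts. They are Bennett's way of computing into a second register and erasing the first \cite{Bennett}, the commutator used by Smith for stable tameness of polynomial automorphisms \cite{Smith}, and conjugation by long dilations, as in the study of distortion \cite{CF}. A clock and registers carrying exponentially small signals also appear in the recent $C^1$ counterexample \cite{OpenAI} to the entropy conjecture.

\subsection{Entropy functions of $\Z^k$-actions}

The \emph{entropy function} of a $\Z^k$-action $\alpha$ is $E_\alpha(n)=h(\alpha(n))$, $n\in\Z^k$. We call a function $E:\Z^k\to[0,\infty)$ \emph{homogeneous} if $E(mn)=|m|E(n)$ for all $m\in\Z$ and $n\in\Z^k$. The construction behind Theorem 1 gives a complete description of entropy functions.

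\begin{ThmTwo}
Let $E:\Z^k\to[0,\infty)$ and $\dim M\ge 2k+9$.

(1) For $1\le r<\infty$, $E$ is the entropy function of a $C^r$ $\Z^k$-action on $M$ if and only if it is homogeneous and $E(n)\le C|n|$ for some constant $C$.

(2) $E$ is the entropy function of a $C^\infty$ $\Z^k$-action on $M$ if and only if it is homogeneous and subadditive.
\end{ThmTwo}

Thus, in finite smoothness, the entropies in different rational directions are subject to no relation other than a common bound.

\subsection{Friedland's entropy of $\Z^k$-actions}

Let $\sigma$ be the shift on $\Omega=\{1,\dots,k\}^{\Z}$ and let
$$
\Psi:\Omega\times M\to\Omega\times M,\qquad \Psi(\omega,x)=(\sigma\omega,f_{\omega_0}(x)).
$$
A probability vector $\nu\in\R^k$ defines the measure $\mathbf P_\nu=\nu^\Z$, of entropy $H(\nu)=-\sum\nu_i\log\nu_i$, and a random $\Z^k$-action $f_\nu$. Its topological entropy $h(f_\nu)$ is the $\mathbf P_\nu$-average of the entropies of $\Psi$ on the fibres $\{\omega\}\times M$. \emph{Friedland's entropy} \cite{Friedland} is the entropy $h(\sigma_\alpha)$ of the shift on the space of sequences $(x_n)\in M^\Z$ with $x_{n+1}\in\{f_1(x_n),\dots,f_k(x_n)\}$. This shift is a factor of $\Psi$. The factor map is injective on $\Omega\times(M\setminus\mathrm{Coinc})$, where
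$$
\mathrm{Coinc}=\{x\in M: f_i(x)=f_j(x)\text{ for some }i\ne j\}
$$
is a closed $\alpha$-invariant set.

Friedland's entropy was computed for algebraic actions in \cite{GP} and \cite{EL}. Zhu \cite{Zhu} expressed it through Lyapunov exponents for $C^2$ actions, assuming that $\Psi$ has a measure of maximal entropy $\mathbf P_\nu\times\mu$ with $\mu$ ergodic and absolutely continuous and $\mu(\mathrm{Coinc})=0$. For invertible actions, Question 2 of that paper can be put as follows.

\begin{QTwo}
Can Friedland's entropy of a general smooth $\Z^k$-action be computed from the Lyapunov spectra of its invariant measures?
\end{QTwo}

Let $\alpha$ be $C^2$ and let $\mu$ be $\alpha$-ergodic. Denote by $\lambda_1,\dots,\lambda_s:\R^k\to\R$ its Lyapunov functionals, with multiplicities $d_j$, and put $\lambda_{i,j}=\lambda_j(e_i)$. We use the Ledrappier--Young formula \cite{LY} in its form for abelian actions (\cite[Theorem 7.7 and Section 13]{BRW}; see also \cite{Hu}, \cite{DQ}). It states that there are transverse dimensions $\gamma_j\in[0,d_j]$, independent of $n$, such that
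\begin{equation}\label{LY}
h_\mu(\alpha(n))=E_\mu(n)\ \text{ for all }n\in\Z^k,\qquad\text{where } E_\mu(v)=\sum_{j=1}^s\gamma_j\max\{\lambda_j(v),0\},\quad v\in\R^k.
\end{equation}

\begin{ThmThree}
(1) Let $\alpha$ be a $C^\infty$ $\Z^k$-action on $M$. Then $\Psi$ has a measure of maximal entropy of the form $\mathbf P_\nu\times\mu$. With $\mu$ ranging over the $\alpha$-ergodic measures, we have $h(f_\nu)=\sup_\mu E_\mu(\nu)$ for every $\nu$, and
\begin{equation}\label{Fried}
h(\sigma_\alpha)\le h(\Psi)=\max_\mu\max_{J\subset\{1,\dots,s(\mu)\}}\log\sum_{i=1}^k\exp\Big(\sum_{j\in J}\gamma_j(\mu)\lambda_{i,j}(\mu)\Big).
\end{equation}
Equality holds if $\mu(\mathrm{Coinc})=0$ for some maximizing $\mu$, in particular if $\mathrm{Coinc}=\emptyset$.

(2) For each $r<\infty$ there are two $C^r$ $\Z^2$-actions $\alpha,\alpha'$ on a closed manifold, both without coincidence points, with the following properties. They have the same invariant measures, their generators have the same $r$-jets on a closed invariant set carrying all these measures, and yet
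$$
h(\sigma_{\alpha'})=\log2,\qquad h(\sigma_\alpha)\ge\log2+\tfrac12 .
$$
\end{ThmThree}

For absolutely continuous $\mu$ one can take $\gamma_j=d_j$, and the expression in (\ref{Fried}) becomes the one in \cite{Zhu}.

\section{A path of conjugate flows along which entropy disappears}

For a vector field $X$ we write $\exp X$ for its time-one map, and $h(X)=h(\exp X)$. We often use the following consequence of the variational principle. If a map preserves a continuous function, then its entropy is the supremum of its entropies on the level sets, because each ergodic measure lives on one of them.

This section is devoted to the following result.

\begin{proposition}\label{key}
There are a closed $8$-manifold $Z$, a $C^\infty$ vector field $V$ on $Z$ with $h(V)=1$, and a constant $C$, such that $\R\times Z$ embeds in $\R^9$ and the following holds. For each $r<\infty$ there are vector fields $V_s$, $0\le s\le1$, on $Z$ such that

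(1) $(s,z)\mapsto V_s(z)$ is $C^r$ on $[0,1]\times Z$;

(2) $h(V_0)=0$ and $\|V_0\|_{C^1}\le Cr$;

(3) $V_{1/T}=(H_T)_*V$ for $T\ge1$, where the $H_T$ are $C^\infty$ diffeomorphisms, and the families $H_T$ and $H_T^{-1}$ are moderate in the sense below.
\end{proposition}

\begin{definition}
Let $\kappa_T(x)$ be a $C^\infty$ function of $T\ge1$ and of a point $x$ in a compact manifold, possibly with corners. It is \emph{moderate}, with constant $C$, if for each $j\ge0$ its derivatives of order $j$ in $(T,x)$ are $O(e^{C(j+1)T})$. The implied constants may depend on $j$. It is \emph{$r$-negligible} if its derivatives of order $0,\dots,r$ in $(T,x)$ are $O(e^{-T})$. For maps and vector fields these words refer to their components after an embedding in a Euclidean space.
\end{definition}

By the Leibniz rule and the chain rule, sums, products and compositions of moderate families are moderate. So are real powers of a moderate function which is bounded below by $e^{-C'T}$. If $\varphi^\tau$ is a $C^\infty$ flow on a closed manifold, the variational equations show by induction that its derivatives of order $j$ are $O(e^{Cj|\tau|})$, with $C$ independent of $j$. Hence $\varphi^{T\eta(x')}(x)$ is moderate in $(x',x)$ for every smooth function $\eta$.

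\subsection{The chaotic flow and its factorization}

We regard $\Sp^2$ as the space of rays in $\R^3$, on which $GL_3^+(\R)$ acts with positive scalars acting trivially. We identify $y\in\R^2$ with the ray through $(y,1)$. In this way every orientation-preserving affine map of $\R^2$ extends to $\Sp^2$. Let
$$
P=\Sp^2\times\Sp^2\times\T,\qquad\T=\R/\Z,
$$
with points $x=(y,w,t)$.

Choose a smooth vector field $Y_t$ on $\R^2$, depending on $t\in\T$ and supported in the open unit disc, whose time-one map has a horseshoe. Let
$$
\varphi^\tau(y,w,t)=(\varphi_t^\tau(y),w,t+\tau)
$$
be the flow of $\partial_t+Y_t(y)$ on $P$. Let $\chi_0:\Sp^2\to[0,1]$ be smooth, equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|<2\}$. The function $\chi(x)=\chi_0(y)\chi_0(w)$ is $\varphi$-invariant. So the field
$$
X=\chi\cdot(\partial_t+Y_t)\quad\text{has the flow}\quad\Phi^\tau(x)=\varphi^{\tau\chi(x)}(x),
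$$
and $h(X)>0$.

Let $D\subset\R^2$ be a closed disc, with points $p=(p_1,p_2)$. On $D\times P$ define
$$
\psi_T(p,x)=(p,\varphi^{Tp_1}(x)),\qquad \iota(p,y,w,t)=(p,w,y,t),
$$
and put $\Lambda_c=D\times\{|y|\le c\}\times\{|w|\le c\}\times\T$.

Let $\di_i^\tau$ be the diagonal $3\times3$ matrix with $i$-th entry $e^\tau$ and the other two entries $1$. Letting $\di_i^\tau$ act on one of the two spheres gives six flows on $P$. We call their generators the \emph{dilation fields}. They have zero entropy, since every orbit converges to a fixed point.

Given $r$ and $L>0$, we call a family $A_T$ of vector fields on $D\times P$ \emph{admissible} if it is tangent to the fibres $\{p\}\times P$ and is of one of two types:
\begin{itemize}
\item[(I)] $A_T=-Tp_1\partial_t$, or $A_T=\pm TL\Delta$ with $\Delta$ a dilation field;
\item[(II)] $A_T$ is $r$-negligible, and $\exp(\tau A_T)$ is moderate, with $\tau\in[-1,1]$ as an additional variable.
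\end{itemize}

\begin{lemma}\label{factor}
There are constants $m$ and $C_0$ such that for every $r$, with $L=C_0r$, there are admissible families $A_{1,T},\dots,A_{m,T}$ for which
$$
b_T=\exp A_{m,T}\circ\cdots\circ\exp A_{1,T}
$$
has the property that $b_T\circ\psi_T-\iota$ is $(r+1)$-negligible on $\Lambda_3$.
\end{lemma}

\begin{proof}
Write $Q=\varphi_t^{Tp_1}$. This is a diffeomorphism of $\R^2$, equal to the identity outside the unit disc, which depends on $(T,p,t)$. Both $Q$ and $Q^{-1}$ are moderate. Fix a smooth map $y\mapsto\bar y$ from $\Sp^2$ to $\R^2$ which is the identity on $\{|y|\le6\}$, and put $\varepsilon=e^{-LT}$. Define
$$
b_T=B_2\circ B_1\circ\exp(-Tp_1\partial_t),
$$
where $B_1$ changes only $w$ and $B_2$ changes only $y$, by the extensions to $\Sp^2$ of the affine maps
$$
B_1:\ w\mapsto Q^{-1}(\bar y)+\varepsilon w,\qquad
B_2:\ y\mapsto-\varepsilon^{-1}DQ(\bar w)^{-1}\big(y-Q(\bar w)\big).
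$$

\emph{Step 1. The approximation.} Let $(p,y,w,t)\in\Lambda_3$. The map $\exp(-Tp_1\partial_t)\circ\psi_T$ sends this point to $(p,Q(y),w,t)$, and $B_1$ sends the result to $(p,Q(y),y+\varepsilon w,t)$. Taylor's formula for $Q$ at the point $y+\varepsilon w$ now gives
$$
b_T\circ\psi_T(p,y,w,t)=(p,\ w-\varepsilon\Sigma,\ y+\varepsilon w,\ t),
$$
where
$$
\Sigma=DQ(y+\varepsilon w)^{-1}\int_0^1\tau\,D^2Q(y+\tau\varepsilon w)(w,w)\,d\tau .
$$
If $\varepsilon\in[0,1]$ is treated as an independent variable, then $\Sigma$ is moderate with a constant $C$ independent of $r$ and $L$. After substituting $\varepsilon=e^{-LT}$, the derivatives of $\varepsilon\Sigma$ and $\varepsilon w$ of order at most $r+1$ are $O(e^{(C(r+2)-L)T})$. It suffices to take $C_0\ge3C+1$.

\emph{Step 2. Elementary matrices.} For $i\ne j$, let $\el_{ij}(\kappa)$ be the elementary $3\times3$ matrix with entry $\kappa$ in position $(i,j)$. Call a family of matrices \emph{tame} if, up to a positive scalar function, it is a fixed finite product of matrices $\el_{ij}(\kappa)$ with moderate entries $\kappa$. Products and inverses of tame families are tame.

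\emph{Claim.} The translations by $Q^{-1}(\bar y)$ and $Q(\bar w)$, and the linear maps $-I$ and $DQ(\bar w)$ of $\R^2$, are tame.

\emph{Proof of Claim.} A translation has the form $\el_{13}(\kappa)\el_{23}(\kappa')$. In $SL_2(\R)$ we have
$$
\diag(a,a^{-1})=\mathsf w(a)\mathsf w(-1),\qquad \mathsf w(a)=\el_{12}(a)\el_{21}(-a^{-1})\el_{12}(a).
$$
It follows that a positive diagonal matrix is tame if its entries are moderate and bounded below by $e^{-C'T}$.

Next let $\mathsf r_\vartheta$ be the rotation of $\R^2$ by the angle $\vartheta$, viewed in $SL_3(\R)$. The loop $\vartheta\in\R/4\pi\Z\mapsto\mathsf r_\vartheta$ is null-homotopic, because $\pi_1(SL_3(\R))=\Z/2\Z$. Subdividing a smooth homotopy, we write it as a finite pointwise product of smooth loops lying in a small neighbourhood of the identity. In that neighbourhood, the decomposition into a lower unipotent, a positive diagonal and an upper unipotent factor is smooth. So $\mathsf r_\vartheta$ is a finite product of elementary matrices whose entries are smooth periodic functions of $\vartheta$. Hence $\mathsf r_\vartheta$ is tame whenever $\vartheta$ is a moderate real function. This includes $-I=\mathsf r_\pi$.

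Finally, the Gram--Schmidt process gives $DQ(\bar w)=\mathsf r_\vartheta\diag(a,a')\el_{12}(\kappa)$. Here $a,a',\kappa,\cos\vartheta,\sin\vartheta$ are moderate and $a,a'\ge e^{-C'T}$. To define $\vartheta$ as a real function, take the continuous argument of $D\varphi_t^\tau(\bar w)e_1$ which vanishes at $\tau=0$, and evaluate it at $\tau=Tp_1$. Then $\vartheta=O(T)$ and $d\vartheta=\cos\vartheta\,d\sin\vartheta-\sin\vartheta\,d\cos\vartheta$, so $\vartheta$ is moderate. The claim follows.

\emph{Step 3. Admissible fields.} The homotheties by $\varepsilon^{\pm1}$ are the maps $\di_3^{\pm LT}$, which are time-one maps of fields of type (I). By the claim, the remaining factors of $B_1$ and $B_2$ are products of maps $\el_{ij}(\kappa)$. Each of these acts on one sphere, and $\kappa$ does not depend on the point of that sphere. Neither these functions $\kappa$ nor their number depend on $r$ or $L$. Now
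$$
\el_{ij}(\kappa)=\di_i^{LT}\,\el_{ij}(e^{-LT}\kappa)\,\di_i^{-LT}.
$$
The outer factors come from fields of type (I). The middle factor is the time-one map of the moderate flow $\tau\mapsto\el_{ij}(\tau e^{-LT}\kappa)$. Its generator is $e^{-LT}\kappa$ times a fixed smooth field, and it is $r$-negligible once $C_0$ is large compared with the constant of $\kappa$. So it is of type (II).
\end{proof}

Lemma \ref{factor} is only approximate and only local. A commutator makes it exact and global. By the \emph{generator} of an isotopy $k_\tau$ we mean the field $(\partial_\tau k_\tau)\circ k_\tau^{-1}$.

\begin{lemma}\label{isotopy}
Let $\ell>0$, and let $\rho$ be a smooth function supported in the interior of $D$ with $|\partial\rho/\partial p_1|<1$. For each $r$ there are isotopies $G_{T,u}$, $0\le u\le\ell$, of $D\times P$, with $G_{T,u}^{\pm1}$ moderate, such that

(1) $G_{T,u}=\id$ for $u$ near $0$ and for $p$ near $\partial D$, while for $u$ near $\ell$ it equals
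$$
\Theta_T(p,x)=(p,\Phi^{T\rho(p)}(x));
$$

(2) the generator of $G_{T,u}$ is $TX^0_u+X^1_u+S_{T,u}$, where $X^0$ and $X^1$ are smooth and independent of $T$, and $S$ is $r$-negligible;

(3) on each fibre $\{p\}\times P$, the field $X^0_u$ is a constant multiple of $\partial_t$ or of a dilation field, and $\|X^0\|_{C^1}\le Cr$ with $C$ independent of $r$.

The fields $X^0$, $X^1$ and $S$ vanish when $(p,u)$ is in a fixed neighbourhood of the boundary of $D\times[0,\ell]$.
\end{lemma}

\begin{proof}
For $0\le\tau\le1$ let
$$
a_\tau(p,x)=\big(p+\tau\rho(p)\chi(x)e_1,\ x\big).
$$
By the bound on $\partial\rho/\partial p_1$, these maps are diffeomorphisms. They are supported in $\supp\rho\times\supp\chi\subset\Lambda_2$. Since $\chi$ is $\varphi$-invariant,
\begin{equation}\label{comm}
\psi_T\circ a_1\circ\psi_T^{-1}(p,x)=\big(p+\rho(p)\chi(x)e_1,\ \varphi^{T\rho(p)\chi(x)}(x)\big)=a_1\circ\Theta_T(p,x).
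\end{equation}

Let $\Xi_T=b_T\circ\psi_T$, with $b_T$ from Lemma \ref{factor}. Choose a smooth function $\zeta:D\to[0,1]$ which equals $1$ near $\supp\rho$ and $0$ near $\partial D$. Let $\hat b_T$ be defined like $b_T$, with $\zeta A_{j,T}$ in place of $A_{j,T}$. The maps $b_T$, $\hat b_T$ and $\Xi_T$ preserve $p$, and $\hat b_T=b_T$ over $\supp\rho$. Therefore (\ref{comm}) gives the exact identity
\begin{equation}\label{word}
\Theta_T=a_1^{-1}\circ\hat b_T^{-1}\circ(\Xi_T\circ a_1\circ\Xi_T^{-1})\circ\hat b_T .
\end{equation}
This is a product of $2m+2$ factors. They are the endpoints of the isotopies
\begin{equation}\label{letters}
a_\tau^{-1},\qquad \exp(\pm\tau\zeta A_{j,T}),\qquad \Xi_T\circ a_\tau\circ\Xi_T^{-1}\qquad(0\le\tau\le1),
\end{equation}
which are moderate together with their inverses.

The generator of the first isotopy does not depend on $T$, and that of the second is $\pm\zeta A_{j,T}$. The generator of the third is $(\Xi_T)_*\dot a_\tau=(D\Xi_T\cdot\dot a_\tau)\circ\Xi_T^{-1}$, where $\dot a_\tau$ is the generator of $a_\tau$. We check that it differs from $\iota_*\dot a_\tau$ by an $r$-negligible field. The map $\Xi_T$ preserves $(p,t)$, and $\Xi_T-\iota$ is $(r+1)$-negligible on $\Lambda_3$. So for large $T$ we have
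$$
\Xi_T(\Lambda_2)\subset\Lambda_{5/2}\subset\Xi_T(\Lambda_3),
$$
and $\Xi_T^{-1}-\iota$ is $(r+1)$-negligible on $\Lambda_{5/2}$ by the inverse function theorem. The chain rule gives the required estimate on $\Lambda_{5/2}$. Outside $\Lambda_{5/2}$ both fields vanish.

Now denote the isotopies (\ref{letters}) by $k^1_\tau,\dots,k^{2m+2}_\tau$, in the order in which their endpoints are applied in (\ref{word}). Choose disjoint closed intervals $I_1<\dots<I_{2m+2}$ in $(0,\ell)$. Let $\tau_j:[0,\ell]\to[0,1]$ be smooth, equal to $0$ to the left of $I_j$ and to $1$ to the right of it. Put
$$
G_{T,u}=k^{2m+2}_{\tau_{2m+2}(u)}\circ\cdots\circ k^1_{\tau_1(u)} .
$$
Then (1) holds. For $u\in I_j$, the generator of $G_{T,u}$ is $\tau_j'(u)$ times the generator of $k^j$ at time $\tau_j(u)$. For all other $u$ it is zero. The fields of type (I) make up $TX^0$, and the remaining ones make up $X^1+S$. Since the intervals are disjoint and $L=C_0r$, we obtain (2) and (3).
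\end{proof}

\subsection{The horocycle flow as a clock}

\begin{proof}[Proof of Proposition \ref{key}]
Let $N$ be the unit tangent bundle of a closed hyperbolic surface. Let $U$ generate its horocycle flow $\mathsf h^u$, and let $\mathsf g^\tau$ be the geodesic flow, with time oriented so that $\mathsf g^\tau_*U=e^{-\tau}U$. Put $Z=N\times P$.

Since $\R\times\Sp^j$ embeds in $\R^{j+1}$, the manifold $\R\times P$ embeds in $\R^6$. The parallelizable $3$-manifold $N$ embeds in $\R^9$. Its normal bundle is stably trivial of rank $6>3$, hence trivial. So $N\times\R^6$, and with it $\R\times Z$, embeds in $\R^9$.

\emph{Step 1. The field $V$.} Fix an embedded flow box $\mathcal B=D\times[0,\ell]\subset N$, with coordinates $(p,u)$ in which $U=\partial_u$. By Hedlund's theorem \cite{Hedlund} the horocycle flow is minimal. So there are a finite smooth partition of unity $\{\pi_j\}$ on $N$ and times $u_j$ with $\mathsf h^{u_j}(\supp\pi_j)\subset\operatorname{int}\mathcal B$. For $c>0$ put
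$$
\beta=c\sum_j\pi_j\circ\mathsf h^{-u_j},\qquad
\eta=c\sum_j\int_{-u_j}^0\pi_j\circ\mathsf h^u\,du,\qquad
\rho(p)=\int_0^\ell\beta(p,u)\,du .
$$
Then $\beta$ is supported in $\operatorname{int}\mathcal B$ and $U\eta=c-\beta$. Fix $c$ so small that $|\partial\rho/\partial p_1|<1$, and let
$$
V=U+cX .
$$
This field generates a product flow and does not depend on $r$. We have $0<h(V)<\infty$.

\emph{Step 2. Three conjugacies.} The map $\mathsf g^{\log T}\times\id$ carries $V$ to $T^{-1}(U+TcX)$. Next, the map $(\theta,x)\mapsto(\theta,\Phi^{-T\eta(\theta)}(x))$ of $N\times P$ carries $U+TcX$ to
$$
U+T(c-U\eta)X=U+T\beta X .
$$

For the third conjugacy, take $G_{T,u}$ from Lemma \ref{isotopy} and consider two diffeomorphisms of $\mathcal B\times P$:
$$
\Gamma_T(p,x,u)=\Big(p,\ \Phi^{T\int_0^u\beta(p,u')du'}(x),\ u\Big),\qquad
\Gamma_T'(p,x,u)=\big(G_{T,u}(p,x),\ u\big).
$$
The first carries $\partial_u$ to $U+T\beta X$, and the second carries $\partial_u$ to $U+TX^0+X^1+S_T$. By Lemma \ref{isotopy}(1) they coincide near the boundary of $\mathcal B\times P$. So $\Gamma_T'\circ\Gamma_T^{-1}$ extends by the identity to a diffeomorphism of $Z$. It carries $U+T\beta X$ to $U+TX^0+X^1+S_T$, where the last three fields are extended by zero.

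Let $H_T$ be the composition of the three conjugacies. Then $H_T^{\pm1}$ are moderate and
$$
(H_T)_*V=X^0+T^{-1}(U+X^1)+T^{-1}S_T .
$$

\emph{Step 3. The limit.} Define $V_0=X^0$ and $V_s=X^0+s(U+X^1)+sS_{1/s}$ for $0<s\le1$. The derivatives of $sS_{1/s}$ of order at most $r$ in $(s,z)$ are $O(s^{-2r}e^{-1/s})$, which proves (1). The field $V_0$ is tangent to the fibres $\{\theta\}\times P$. On each of them it is a constant multiple of $\partial_t$ or of a dilation field. Hence $h(V_0)=0$, and (2) follows from Lemma \ref{isotopy}(3). Dividing $V$ and all the $V_s$ by $h(V)$ completes the proof.
\end{proof}

\section{Entropy functions of $C^r$ and $C^\infty$ $\Z^k$-actions}

We first turn the path of Proposition \ref{key} into commuting flows. For $l\ge1$ let
$$
O=\{(\delta,q)\in(-1,1)\times\R^l:\ \delta>0,\ |q|<1\}.
$$

\begin{proposition}\label{model}
For each $r<\infty$ there are commuting vector fields $W_0,W_1,\dots,W_l$ on $(-1,1)\times\R^l\times Z$, with $W_0$ of class $C^r$ and the others of class $C^\infty$, such that

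(1) all of them preserve $\delta$, and $W_0$ preserves $q$;

(2) outside $O\times Z$ we have $W_0=V_0$ and $W_1=\dots=W_l=0$;

(3) there is a diffeomorphism from $O\times Z$ onto $(0,1)\times\R^l\times Z$, with coordinates $(\delta,u,z)$, which preserves $\delta$ and carries $W_0$ to $V$ and $W_i$ to $\partial/\partial u_i$, $1\le i\le l$.
\end{proposition}

\begin{proof}
Write $\varrho=1-|q|^2$. Let $s=(\delta\varrho)^{r+1}$ on $O$ and $s=0$ elsewhere. This is a $C^r$ function, so $W_0(\delta,q,z)=V_{s(\delta,q)}(z)$ is a $C^r$ vector field. On $O$ put
$$
T=1/s,\qquad m=4(r+1),\qquad u=q\exp(\delta^{-m}+\varrho^{-m}).
$$
The map $(\delta,q,z)\mapsto(\delta,u,H_T^{-1}(z))$ is a diffeomorphism onto $(0,1)\times\R^l\times Z$, and it carries $W_0$ to $V$. On $O\times Z$, define $W_i$ as the pull-back of $\partial/\partial u_i$. Explicitly,
$$
W_i=\xi_i+(\xi_iT)\,(\partial_TH_T)\circ H_T^{-1},\qquad
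\xi_i=\exp(-\delta^{-m}-\varrho^{-m})\Big(e_i-\frac{2m\,q_i\,q}{\varrho^{m+1}+2m|q|^2}\Big),
$$
where $\xi_i$ is a vector field in the $q$-direction.

We have $\delta^{-1},\varrho^{-1}\le T$ and $\delta^{-m}+\varrho^{-m}\ge2(\delta\varrho)^{-m/2}=2T^2$. Since $H_T^{\pm1}$ are moderate, each derivative of $W_i$ is $O(e^{C'T-2T^2})$, with $C'$ depending on the order. Thus every derivative tends to zero at the boundary of $O$ faster than any power of $\delta\varrho$. So $W_i$ extends by zero to a $C^\infty$ field. The brackets vanish on $O\times Z$ by (3), on its closure by continuity, and elsewhere by (2).
\end{proof}

Multiplying commuting fields by common first integrals keeps them commuting. We use this to make the supports compact.

\begin{proof}[Proof of Theorem 1]
Take $l=1$ and restrict $W_0,W_1$ to $\delta=1/2$. Add a parameter $q'\in\R^{d-9}$ which the fields do not move. Let $\varpi=\varpi_1(q)\varpi_2(q')$, where the $\varpi_i$ are smooth compactly supported functions with values in $[0,1]$. We take $\varpi_1=1$ on $[-1,1]$, and $\varpi_2$ positive exactly on an open ball, with $\varpi_2(0)=1$. Then $\varpi$ is a first integral of $W_0$ and $W_1$. Embed $\R^{d-9}\times\R\times Z$ as an open subset of a ball in $M$, extend $\varpi W_0$ and $\varpi W_1$ by zero, and define
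$$
f=\exp\big(\varpi(W_0+W_1)\big),\qquad g=\exp(-\varpi W_1).
$$
These maps commute, and $f\circ g=\exp(\varpi W_0)$.

Let $\mathcal D$ be the invariant open set where $|q|<1$ and $\varpi>0$. On $\mathcal D$ the maps $f$ and $g$ translate the coordinate $u$ by $\varpi$ and $-\varpi$ respectively. By Poincar\'e recurrence, $\mathcal D$ has measure zero for every $f$-invariant measure and for every $g$-invariant measure. Off $\mathcal D$, the map $g$ is the identity, while $f$ is either the identity or acts on a copy of $Z$ as $\exp(\varpi V_0)$. Hence $h(f)=h(g)=0$.

The map $f\circ g$ preserves each copy $\{(q',q)\}\times Z$. There it is smoothly conjugate to $\exp(\varpi V)$ if $|q|<1$, and it equals $\exp(\varpi V_0)$ otherwise. Therefore $h(f\circ g)=h(V)=1$.

Finally, $R(f\circ g)$ is the supremum of the top Lyapunov exponents of the ergodic measures. The derivative is block triangular and induces the identity on the $(q',q)$-directions. So each nonzero exponent is an exponent along $Z$, and it is bounded by a constant times $\max\{\|V\|_{C^1},\|V_0\|_{C^1}\}$. This is at most $Cr$.
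\end{proof}

The positive results come from the following averaging argument, which is how one passes from (\ref{submu}) to (\ref{sub}) in class $C^\infty$.

\begin{lemma}\label{average}
Let $F$ be a $C^r$ diffeomorphism of $M$, $2\le r\le\infty$, which commutes with a $\Z^k$-action $\alpha$, and let $\m$ be $F$-invariant. Then every limit point $\m'$ of the measures $j^{-k}\sum_{n\in\{1,\dots,j\}^k}\alpha(n)_*\m$ is invariant under $F$ and $\alpha$, and
$$
h_{\m'}(F)\ge h_\m(F)-\frac dr R(F).
$$
\end{lemma}

\begin{proof}
Invariance is clear. Each $\alpha(n)$ conjugates $F$ to itself and entropy is affine, so all the averages have entropy $h_\m(F)$. The defect of upper semicontinuity of entropy is at most the tail entropy \cite{Mis76}, which is at most $dR(F)/r$ by \cite{Buzzi}. For $r=\infty$, entropy is upper semicontinuous by \cite{Newhouse}.
\end{proof}

Apply the lemma to $F=f\circ g$ and the action generated by $g$, and then use (\ref{submu}). This gives (\ref{defect}).

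\begin{proof}[Proof of Theorem 2]
(1) The conditions are necessary, because $h(F^m)=|m|h(F)$ and $h(F)\le d\log\sup\|DF\|$.

Conversely, let $E$ be homogeneous with $E(n)\le C|n|$. Let $n_1,n_2,\dots$ be the primitive vectors with $E(n_j)>0$, one from each pair $\pm n$. This list may be finite or empty. Put
$$
v_j=E(n_j)\frac{n_j}{|n_j|^2},\qquad\delta_j=\frac1{j+1},\qquad
K=\{(v_j,\delta_j)\}_j\cup\big(\{|v|\le C\}\times\{0\}\big).
$$
Since $|v_j|\le C$, the set $K\subset\R^k\times(-1,1)$ is compact. Choose a smooth function $\kappa(v,\delta)\ge0$ which vanishes exactly on $K$, and define linear maps of $\R^k$ by
$$
\Pi(v,\delta)n=\big(|v|^2+\kappa(v,\delta)\big)n-\langle v,n\rangle v .
$$
Taking the inner product with $n$, we see that for $\delta>0$ and $n\in\Z^k\setminus\{0\}$,
\begin{equation}\label{kernel}
\Pi(v,\delta)n=0\iff(v,\delta)=(v_j,\delta_j)\text{ and }n\in\Z n_j\text{ for some }j.
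\end{equation}

Take Proposition \ref{model} with $l=k$, and add the parameter $v\in\R^k$. Let $\varpi=\varpi_1(q)\varpi_2(v,\delta)$ be a product of compactly supported smooth functions with values in $[0,1]$, such that $\varpi_1=1$ on $\{|q|\le1\}$ and $\varpi_2=1$ on $K$. The formula
$$
\alpha(n)=\exp\Big(\varpi\,\langle v,n\rangle W_0+\varpi\sum_{i=1}^k\big(\Pi(v,\delta)n\big)_iW_i\Big)
$$
defines a compactly supported $C^r$ action, since the coefficients are common first integrals and are linear in $n$. The phase space is diffeomorphic to an open subset of $\R^{2k+9}$. We transplant the action to $M$ as in the proof of Theorem 1.

Fix $n\ne0$ and consider an ergodic measure of $\alpha(n)$. If it lives where $\varpi=0$ or $(\delta,q)\notin O$, its entropy is zero. Otherwise it lives on a level set of $(v,\delta)$ on which $\alpha(n)$ translates $u$ by $\varpi\Pi(v,\delta)n$. Recurrence forces $\Pi(v,\delta)n=0$. By (\ref{kernel}) this is impossible when $E(n)=0$. When $n\in\Z n_j$, it leaves only the level $(v_j,\delta_j)$. There $\alpha(n)$ is conjugate to $\id\times\exp(\langle v_j,n\rangle V)$, so the supremum of the entropies of its invariant measures is $|\langle v_j,n\rangle|=E(n)$. Hence $E_\alpha=E$.

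(2) Necessity is Hu's theorem, that is, (\ref{defect}) with $r=\infty$. Conversely, a homogeneous subadditive function extends to a seminorm on $\R^k$. So $E(n)=\max_{v\in K}|\langle v,n\rangle|$ for some compact set $K\subset\R^k$. Let $\kappa(v)\ge0$ be smooth and vanish exactly on $K$. Choose compactly supported smooth functions $\varpi(v)$, $b(q)$, $c(q)$ with values in $[0,1]$, where $q\in\R$, such that $\varpi=1$ on $K$, $b(0)=1$ and $c>0$ on $\supp b$. On $\R^k\times\R\times Z$ put
$$
\alpha(n)=\exp\Big(\varpi(v)\langle v,n\rangle\big(b(q)V+\kappa(v)c(q)\partial_q\big)\Big).
$$
On a level $v\notin K$, every recurrent point of $\alpha(n)$ is fixed. On a level $v\in K$ the entropy is $|\langle v,n\rangle|$. Transplanting this action to $M$ gives $E_\alpha=E$.
\end{proof}

\section{An application: Friedland's entropy of smooth $\Z^k$-actions}

We use the fact that $\Psi$ commutes with the maps $\id\times\alpha(n)$, so that together they form a $\Z^{k+1}$-action. This action can be made smooth as follows.

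Let $\tilde\alpha$ be the suspension of $\alpha$. It is an $\R^k$-action on a bundle $\tilde M$ over $\T^k$, and we identify $M$ with the fibre over $0$. Realize $(\Omega,\sigma)$ as a horseshoe of a $C^\infty$ diffeomorphism $\tilde\sigma$ of $\Sp^2$. Choose a smooth map $c:\Sp^2\to\R^k$ which equals $e_i$ near $\{\omega_0=i\}$. Then
$$
\tilde\Psi(z,x)=\big(\tilde\sigma(z),\tilde\alpha(c(z))x\big)
$$
is a diffeomorphism of $\Sp^2\times\tilde M$, as smooth as $\alpha$. It commutes with each $\id\times\tilde\alpha(n)$ and restricts to $\Psi$ on $\Omega\times M$. Near that set it is locally the product of $\tilde\sigma$, of the identity of $\T^k$ and of some $f_i$.

For Bernoulli measures $\mathbf Q$, the next lemma is the entropy formula of \cite{Zhu} when $\mu$ is absolutely continuous, and a version for general $\mu$ is stated in \cite{Zhu2}. We need it for every ergodic $\mathbf Q$, with coefficients which do not depend on $\mathbf Q$.

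\begin{lemma}\label{product}
Let $\alpha$ be $C^2$ and let $\mu$ be $\alpha$-ergodic. Let $\mathbf Q$ be an ergodic measure of $\sigma$, and put $\nu_i=\mathbf Q\{\omega_0=i\}$. Then
$$
h_{\mathbf Q\times\mu}(\Psi)=h_{\mathbf Q}(\sigma)+E_\mu(\nu).
$$
\end{lemma}

\begin{proof}
The measure $\mathbf Q\times\mu$ is ergodic for the action $(m,n)\mapsto\tilde\Psi^m\circ(\id\times\tilde\alpha(n))$. Denote by $e(m,n)$ the entropy of this element. For a nonzero vector $\xi$ in the $j$-th Oseledets space of $\mu$ we have $\log\|D\alpha(n)\xi\|=\lambda_j(n)+o(|n|)$, see \cite[Theorem 2.4]{BRW}. So by Birkhoff's Ergodic Theorem the Lyapunov functionals along $TM$ are $\lambda_j(m\nu+n)$. The remaining functionals are multiples of $m$. Applying (\ref{LY}) to the $\Z^{k+1}$-action, we find constants $a$ and $\gamma_j'$ such that
$$
e(m,n)=am+E'(m\nu+n)\quad(m\ge0),\qquad E'(v)=\sum_j\gamma_j'\max\{\lambda_j(v),0\}.
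$$
Taking $m=0$ gives $E'=E_\mu$ on $\Z^k$, and hence on $\R^k$ by homogeneity and continuity.

The Abramov--Rokhlin formula \cite{AR} and Ruelle's inequality for random maps \cite{BB} give
$$
m\,h_{\mathbf Q}(\sigma)\le e(m,n)\le m\,h_{\mathbf Q}(\sigma)+\sum_jd_j\max\{\lambda_j(m\nu+n),0\}.
$$
Choose $n=n(m)$ with $m\nu+n$ bounded, divide by $m$ and let $m\to\infty$. We get $a=h_{\mathbf Q}(\sigma)$. The lemma is the case $(m,n)=(1,0)$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
(1) Let $\m$ be a $\Psi$-invariant measure whose projection $\mathbf Q$ to $\Omega$ is ergodic, and let $\nu_i=\mathbf Q\{\omega_0=i\}$. Apply Lemma \ref{average} to the $C^\infty$ map $\tilde\Psi$. We get a measure $\m'$ on $\Omega\times M$ which projects to $\mathbf Q$, is invariant under $\Psi$ and $\id\times\alpha$, and satisfies $h_{\m'}(\Psi)\ge h_\m(\Psi)$.

The conditional measures $\mu_\omega$ of $\m'$ on $M$ are $\alpha$-invariant, so $\mu_{\sigma\omega}=(f_{\omega_0})_*\mu_\omega=\mu_\omega$ almost everywhere. By ergodicity they do not depend on $\omega$, that is, $\m'$ is a product. Decompose its second factor into $\alpha$-ergodic components. Then $h_{\m'}(\Psi)$ is the average of the entropies of the corresponding products. By Lemma \ref{product}, there is therefore an $\alpha$-ergodic $\mu$ with
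\begin{equation}\label{upper}
h_\m(\Psi)\le h_{\mathbf Q}(\sigma)+E_\mu(\nu)\le H(\nu)+E_\mu(\nu)=h_{\mathbf P_\nu\times\mu}(\Psi).
\end{equation}

By the relative variational principle \cite{LW}, $h(f_\nu)$ is the supremum of $h_\m(\Psi)-H(\nu)$ over the invariant measures projecting to $\mathbf P_\nu$. So (\ref{upper}) and Lemma \ref{product} give $h(f_\nu)=\sup_\mu E_\mu(\nu)$.

Entropy is upper semicontinuous for $\tilde\Psi$, so $\Psi$ has an ergodic measure of maximal entropy. Applying (\ref{upper}) to it, we find a measure of maximal entropy of the form $\mathbf P_\nu\times\mu$. Hence
\begin{equation}\label{max}
h(\Psi)=\max_{\mu,\nu}\big\{H(\nu)+E_\mu(\nu)\big\}=\max_\mu\max_J\max_\nu\Big\{H(\nu)+\sum_{i=1}^k\nu_i\sum_{j\in J}\gamma_j\lambda_{i,j}\Big\}.
\end{equation}
Since $\max_\nu\{H(\nu)+\sum\nu_ia_i\}=\log\sum e^{a_i}$, this is (\ref{Fried}). If $\mu(\mathrm{Coinc})=0$ for a maximizing $\mu$, then the factor map is injective on a set of full measure for a measure of maximal entropy $\mathbf P_\nu\times\mu$. As in \cite{Zhu}, it follows that $h(\sigma_\alpha)=h(\Psi)$.

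(2) Take $f$, $g$ and $\mathcal D$ from the proof of Theorem 1, and let $\mathsf r$ be a nontrivial rotation of $\T$. On $M\times\T$ put $f_1=f\times\mathsf r$ and $f_2=g\times\id$. Let $\alpha$ be generated by $f_1,f_2$ and let $\alpha'$ be generated by $f_1,f_2^{-1}$. Neither action has coincidence points, so their Friedland entropies are the entropies of the skew products $\Psi$ and $\Psi'$.

The two actions generate the same group, so they have the same invariant measures. All of these live on the closed invariant set $\mathcal C=(M\setminus\mathcal D)\times\T$. The field $\varpi W_1$ vanishes to infinite order off $\mathcal D$. So $f_2$ and $f_2^{-1}$ both have the jet of the identity along $\mathcal C$.

On $\mathcal D\times\T$ both generators of $\alpha'$ increase $u$ by $\varpi$. Hence every $\Psi'$-invariant measure lives on $\Omega\times\mathcal C$. There each fibre map is either $f_1$, which has zero entropy, or the identity. So all the fibre entropies vanish, and Bowen's inequality \cite[Theorem 17]{Bowen} gives $h(\Psi')=\log2$.

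For $\alpha$, consider the words of length $2n$ which contain each symbol $n$ times. Each of them composes to $(f_1\circ f_2)^n$. Over the sequences made of such words, $\Psi^{2n}$ is the direct product of a full shift on $\binom{2n}{n}$ symbols with $(f_1\circ f_2)^n$. Since $h(f_1\circ f_2)=1$,
$$
h(\Psi)\ge\frac1{2n}\Big(\log\binom{2n}n+n\Big)\longrightarrow\log2+\frac12\qquad(n\to\infty).
$$
This completes the proof.
\end{proof}

\begin{remark}
Some condition on $\mathrm{Coinc}$ is needed for equality in (\ref{Fried}), as the case $f_1=f_2$ shows. The condition in Theorem 3 holds whenever $\mathrm{Coinc}$ is countable and some generator $f_i$ has positive entropy. Indeed, $E=\sup_\mu E_\mu$ is a seminorm, and $E(e_i)=h(f_i)>0$ by Lemma \ref{average}. Let $\bar\nu$ be the uniform vector. Either $E(\bar\nu)>0$, or $E((1-t)\bar\nu+te_i)=tE(e_i)$ while $H$ decreases only by $O(t^2)$. In both cases $h(\Psi)>\log k$ by (\ref{max}). So a maximizing measure has $E_\mu\ne0$, and therefore has no atoms.
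\end{remark}

\begin{remark}
We do not know the smallest dimension in which Theorem 1 holds. Our examples concern topological entropy, and they do not decide whether (\ref{submu}) holds for $C^1$ diffeomorphisms. Non-invertible actions, which are also part of the question in \cite{Zhu}, are not covered by Theorem 3(1).
\end{remark}

\end{document}
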